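# The directional zero–one law and the law of large numbers for random walks in exponentially mixing environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nearest-neighbour random walks in stationary, uniformly elliptic random environments on $\mathbb Z^d$, $d\ge2$, under an exponential mixing condition. The condition covers Dobrushin–Shlosman Gibbs fields and all finite-range dependent fields. We prove that the probability of escape in any fixed direction is zero or one, and that the walk has a single deterministic limiting velocity. No transience or ballisticity assumption is made.

## 1. Introduction

### 1.1 The result

An environment $\omega$ assigns a probability vector $(\omega(x,e))_{|e|=1}$ to each $x\in\mathbb Z^d$. Let $P_x^\omega$ be the law of the corresponding Markov chain $(X_t)$ started at $x$. The environment has law $\mathbb P$, with expectation $\mathbb E$. We assume that $\mathbb P$ is stationary and uniformly elliptic: $\omega(x,e)\ge\kappa>0$. The annealed law is $P=\mathbb P\otimes P_0^\omega$, with expectation $E$. Distances are Euclidean. For a unit vector $\ell$, put $A_\ell=\{X_t\cdot\ell\to+\infty\}$.

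**Condition (M).** There are an integer $r\ge1$ and constants $\gamma>0$, $C_0\ge0$ with the following property. Let $U,V\subset\mathbb Z^d$ be finite with $\operatorname{dist}(U,V)\ge r$, and let $f,g\ge0$ be bounded measurable functions of $\omega|_U$ and $\omega|_V$ respectively. Then
$$
e^{-I(U,V)}\,\mathbb Ef\,\mathbb Eg\le\mathbb E[fg]\le e^{I(U,V)}\,\mathbb Ef\,\mathbb Eg,
\qquad I(U,V):=C_0\sum_{x\in U,\,y\in V}e^{-2\gamma|x-y|}.
$$

Call an event on infinite paths *invariant* if it is unaffected by translating the path and by deleting its first step.

**Theorem 1.** *Let $d\ge2$, and let $\mathbb P$ be stationary, uniformly elliptic and satisfy (M).*

*(a) For every unit vector $\ell$, $P(A_\ell)\in\{0,1\}$.*

*(b) There is a deterministic $v\in\mathbb R^d$ such that $X_t/t\to v$ almost surely.*

*(c) If $P(A_\ell)>0$ for some $\ell$, then every invariant event has probability $0$ or $1$.*

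Every finite-range dependent field satisfies (M) with $C_0=0$.

Guo's condition $(*)$ from [G] also implies (M). That condition concerns $r$-Markov fields. For finite $\Delta\subset V'$ with $\Delta$ at distance at least $r$ from $(V')^c$, it bounds the density between the conditional laws of $\omega|_\Delta$, given two configurations on $(V')^c$ that differ only on $A$, by $\exp(C\sum_{x\in A,y\in\Delta}e^{-\gamma'|x-y|_1})$. Take $\Delta=U$, $V'=[-n,n]^d\setminus V$ and $A=(V')^c$. Averaging over either configuration gives two-sided bounds on $\mathbb E[f\mid\omega|_A]/\mathbb Ef$. Multiplying by $g$, integrating and letting $n\to\infty$ gives (M).

In particular, by [R1, Lemma 9], Theorem 1 applies to Gibbsian environments satisfying the Dobrushin–Shlosman strong mixing condition.

### 1.2 Previous results and what is new

**Independent and finite-range environments.** For i.i.d. uniformly elliptic environments, Kalikow's law states that $P(A_\ell\cup A_{-\ell})\in\{0,1\}$ [K, SZ]. Sznitman–Zerner [SZ] and Zerner [Z] proved a law of large numbers with at most two possible velocities. Zerner and Merkl [ZM] proved (a) for $d=2$. Berger [B] showed that at most one velocity is nonzero when $d\ge5$.

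In 2026, OpenAI proved (a) for $d\ge3$, first for i.i.d. strictly elliptic environments [O1] and then for uniformly elliptic finite-range dependent environments [O2]. Both proofs rest on exact independence of separated regions.

**Mixing environments of infinite range.** A deterministic velocity was known under additional ballisticity-type hypotheses; see [R1, CZ, Gu]. Without them, Rassoul-Agha [R2] and Guo [G] showed that there are at most two velocities. Guo also showed that, under $(*)$, at most one of them is nonzero when $d\ge5$. This left open two opposite velocities for $d=2,3,4$, and a random choice between zero and a nonzero velocity in every $d\ge2$.

Some quantitative hypothesis is needed. Statement (a) fails for a uniformly elliptic environment with polynomially decaying local covariances when $d\ge3$ [BZZ], and for a mixing one when $d=2$ [H].

**What is new.** Part (b) replaces the main theorem of [G] by a full law of large numbers, in every dimension $d\ge2$ and under a weaker hypothesis. Part (a) contains the theorem of [O2] and extends it to dependence of infinite range. To my knowledge, neither the planar case of (a) nor Kalikow's law was previously known in general under $(*)$. We keep uniform ellipticity, so the non-uniformly elliptic case of [O1] is not covered.

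### 1.3 Method and credits

We take the following ideas from [O1, O2]:

- starting an opposite path at the endpoint of the walk;
- controlling this alignment by the running maxima of the endpoint's posterior probabilities;
- telescoping entropy over dyadic scales;
- turning the walk around at a tilted record.

Restarting along paths that interact boundedly with a half-space is an idea of [G]. Lemma 6.2 adapts counting arguments of [Z, G]. We prove all the estimates we use.

There are three new ingredients.

1. Under (M), a half-space is never independent of the rest of the environment, however wide the gap. We show that a transient walk nevertheless interacts boundedly with the half-space behind it, even at zero speed (Section 3).
2. Two paths at distance $\rho$ interact with strength about $e^{-\gamma\rho}$. Joining them by ellipticity costs $\kappa^{C\rho}$, which may be much smaller. We show that if both $A_\ell$ and $A_{-\ell}$ are possible, they can be joined at cost $e^{-\varepsilon\rho}$ for any $\varepsilon>0$ (Lemma 4.4).
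3. We use the entropy bound to truncate the posterior maxima scale by scale. This gives a geometrically summable contact estimate that needs no regeneration structure (Section 5).

## 2. Notation

Positive constants $c,C$ may change from line to line. The filtration $\mathcal F_t=\sigma(X_0,\dots,X_t)$ does not reveal the environment. We write $X[s,t]$ for the *set* $\{X_s,\dots,X_t\}$, and similarly $X[s,t)$.

For a finite nearest-neighbour path $\pi=(x_0,\dots,x_t)$, put
$$
\pi^\circ=\{x_0,\dots,x_{t-1}\},\qquad p_\omega(\pi)=\prod_{i<t}\omega(x_i,x_{i+1}-x_i),\qquad W(\pi)=\mathbb E\,p_\omega(\pi).
$$
A *family* is a set of paths with a common starting point, none of which is a proper prefix of another. Its *weight* is the sum of $W$ over its members. This is the annealed probability that the walk from that point begins with one of them.

For a constant $C_1$ we have
$$
I(U,V)=I(V,U)\le C_1\sum_{x\in U}e^{-\gamma\operatorname{dist}(x,V)}. \tag{2.1}
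$$
If $f\ge0$ is a bounded function of $\omega|_V$ and $\operatorname{dist}(\pi^\circ,V)\ge r$, then (M) gives
$$
e^{-I(\pi^\circ,V)}W(\pi)\,\mathbb Ef\le\mathbb E[f\,p_\omega(\pi)]\le e^{I(\pi^\circ,V)}W(\pi)\,\mathbb Ef. \tag{2.2}
$$

We often concatenate translated families, joined by prescribed paths called *connectors*. The result is again a family. A connector of length $q$ has quenched weight in $[\kappa^q,1]$, so its sites can be ignored when (2.2) is applied to the other pieces. The *interaction* of a piece $\pi$ is $I(\pi^\circ,V)$, where $V$ is the union of the sets $\pi_i^\circ$ over the earlier pieces.

For a unit vector $u$, let $e_u$ be a unit lattice vector maximizing $e\cdot u$, so that $e_u\cdot u\ge d^{-1/2}$. Put
$$
T_a^u=\inf\{t:X_t\cdot u\ge a\},\qquad D^u=\inf\{t:X_t\cdot u<0\}.
$$
We drop the superscript when it is clear. For integers $a\ge0$ with $T_a<\infty$, we have $X_{T_a}\cdot u<a+1$, and hence $T_{a+1}>T_a$. A *$u$-record* is a time $t$ with $X_t\cdot u\ge X_s\cdot u$ for all $s\le t$.

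By ellipticity, each visit to a fixed slab is followed, with probability bounded below, by an exit through its top within a bounded time. Hence almost surely
$$
\sup_t X_t\cdot u<\infty\ \Longrightarrow\ A_{-u}. \tag{2.3}
$$
On $A_u$ the minimum of $X_t\cdot u$ is attained. Take a countable union over its time and location, and use the quenched Markov property and stationarity. This shows that for invariant $\mathcal B$,
$$
P(\mathcal B\cap A_u)>0\ \Longrightarrow\ P(\mathcal B\cap A_u\cap\{D^u=\infty\})>0. \tag{2.4}
$$

## 3. Transient directions

### 3.1 Tubes

A *bridge of height $L$* is a path from $0$ that stays in $\{x\cdot u\ge0\}$ and is stopped at $T_L$. For integers $L\ge1$, put
$$
s_u(L)=P(T_L<D),\qquad s_u(L,t)=P(T_L<D,\ T_L\le t).
$$
Call $u$ *soft* if $\limsup_L L^{-1}\log s_u(L)=0$. If $u$ is not soft, then $s_u(L)\le e^{-cL}$ for large $L$.

A pair $(v,\alpha)\in\mathbb Z^d\times(0,\infty)$ is a *tube* if, for some $t_0<\infty$ and every $n\ge0$, there is a family of paths from $0$ to $nv$ with the following properties. Its weight is at least $e^{-\alpha n}$. Its members have length at most $t_0n$ and stay within distance $t_0$ of the segment $[0,nv]$.

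**Lemma 3.1.** *If $u$ is soft, then for every $\varepsilon>0$ there is a tube with $\alpha\le\varepsilon\,v\cdot u$.*

*Proof.* From any point of $\{0\le x\cdot u<L\}$, the walk leaves this slab within $\lceil\sqrt dL\rceil$ steps with probability at least $\kappa^{\lceil\sqrt dL\rceil}$. So there is $a<\infty$ with $P(T_L\wedge D>e^{aL})\le e^{-L}$ for large $L$. By softness, $s_u(L,e^{aL})=e^{-o(L)}$ along some sequence $L\to\infty$.

Let $\beta=\limsup_n\,-n^{-1}\log s_u(n,n^2)$, which is finite by ellipticity. We claim that $\beta=0$. Fix an integer $m>a/\gamma$, take $L$ in the above sequence, and put $q=\lceil\sqrt L\rceil$. Repeat the following cycle:

- a *long* bridge, of height $L$ and length at most $e^{aL}$;
- a connector of $q$ steps $e_u$;
- a *short* bridge, of height $mL$ and length at most $(mL)^2$;
- a connector of $q$ steps $e_u$.

Distinct bridges are at distance at least $q/\sqrt d$. A long bridge is at distance at least $mL$ from all bridges that precede the last short one. By (2.1), for large $L$ the interaction of each bridge is at most
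$$
C_1(mL)^2e^{-\gamma q/\sqrt d}+C_1e^{aL-\gamma mL}\le1.
$$
For fixed $L$, a sequence of $\lceil n/((m+1)L)\rceil$ cycles reaches height $n$ in $O(n)$ steps without going below $0$. Thus (2.2) gives
$$
\beta\le\frac{2+2q\log(1/\kappa)-\log s_u(L,e^{aL})-\log s_u(mL,(mL)^2)}{(m+1)L}.
$$
Letting $L\to\infty$ along the sequence yields $\beta\le m\beta/(m+1)$. So $\beta=0$.

It follows that for each large $L$ there is an $x$ such that the bridges of height $L$ and length at most $L^2$ ending at $x$ have weight at least $(2L^2+1)^{-d}s_u(L,L^2)=e^{-o(L)}$. Concatenate such bridges, following each by $q$ steps $e_u$. Each interaction is again at most $1$. This gives a tube with $v=x+qe_u$, $v\cdot u\ge L$ and $\alpha=o(L)$. ∎

**Lemma 3.2.** *Let $u$ be soft and $\varepsilon>0$. There is $C$ such that for all $a\ge0$ and $L\ge1$,*
$$
E\,\#\{x\in X[0,T_a^u):x\cdot u\ge a-L\}\le Ce^{\varepsilon L}.
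$$

*Proof.* We may assume that $L$ is large. Take a tube with $\alpha\le\varepsilon v\cdot u/2$, and put $n=\lceil L/(v\cdot u)\rceil$. For $x$ with $a-L\le x\cdot u<a$, let $V_x$ be the set of sites within distance $t_0$ of $[x,x+nv]$. Let $\sigma_x$ be the first time the walk is within distance $\sqrt L$ of $V_x$.

Since $|V_x|\le CL$, we have $I(V_x,X[0,\sigma_x))\le1$. From $X_{\sigma_x}$, a connector of length at most $C\sqrt L$ leads to some point $x+jv$ with $0\le j\le n$. The tube then leads to $x+nv$, whose height is at least $a$. By (2.2),
$$
P(\sigma_x<T_a\le\sigma_x+CL)\ge e^{-1}\kappa^{C\sqrt L}e^{-\alpha n}P(\sigma_x<T_a).
$$
On the event on the left, $|x-X_{T_a}|\le C'L$. So that event occurs for at most $C''L^d$ sites $x$. Summing over $x$ gives $\sum_xP(\sigma_x<T_a)\le Ce^{\varepsilon L}$. Every site $x$ counted in the lemma has $\sigma_x<T_a$. ∎

**Lemma 3.3.**

*(i) If $u$ is soft and $-u$ is not, then $P(A_u)=1$.*

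*(ii) Almost surely on $A_u$, $\ \sum_{x\in X[0,\infty)}e^{-\gamma x\cdot u/2}<\infty$.*

*Proof.* Suppose $u$ is soft and $-u$ is not. Let $\zeta_n<\infty$ be the exit time from $\{|x\cdot u|<n\}$, and fix a small $\varepsilon>0$. By Lemma 3.2 and Borel–Cantelli, almost surely $|X[0,\zeta_n]|\le e^{\varepsilon n}$ for large $n$. This set is connected, so it then lies in the ball of radius $e^{\varepsilon n}$.

Suppose that by time $\zeta_n$ the height falls $\lfloor n/4\rfloor$ below its running maximum. That maximum was first attained at the first visit to some site, and from this visit the walk performs a bridge of height $\lfloor n/4\rfloor$ in direction $-u$. By the quenched strong Markov property, the probability that this happens from some site in the ball is at most
$$
(2e^{\varepsilon n}+1)^d\,s_{-u}(\lfloor n/4\rfloor),
$$
which is summable for small $\varepsilon$. Hence almost surely, for large $n$, we have $\zeta_n=T_n$ and $X_t\cdot u\ge n/2$ for $\zeta_{n-1}\le t\le\zeta_n$. This proves (i). It also proves (ii) in this case, since $\sum_ne^{\varepsilon n-\gamma n/4}<\infty$.

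For (ii) we may assume $P(A_u)>0$, and then $u$ is soft by (2.4). The remaining case is that $-u$ is soft too. Lemma 3.2 for $-u$ bounds the expected number of sites of $X[0,T_a^{-u})$ with $x\cdot u\le i$ by $Ce^{\gamma(a+i)/4}$. Therefore the sum in (ii), restricted to $X[0,T_a^{-u})$, has finite mean. On $A_u$ we have $T_a^{-u}=\infty$ for some integer $a$. ∎

### 3.2 Restarting at a record

For $K\ge1$, let $R=R_{u,K}$ be the first time $t$ at which
$$
X_t\cdot u<0\qquad\text{or}\qquad\sum_{x\in X[0,t]}e^{-\gamma x\cdot u/2}>K.
$$
A finite path from $0$ is *tame* if $R$ does not occur strictly before its last time. If $P(A_u)>0$, then $P(R=\infty)>0$ for large $K$, by (2.4) and Lemma 3.3.

Put $q_0=\lceil2\sqrt d\,(r+1)\rceil$. Let $T$ be a stopping time that is a $u$-record when finite, and let $\mathcal P$ be a family of tame paths. Let $F$ be the event that after $T$ the walk makes $q_0$ steps $e_u$ and then follows a translate of a member of $\mathcal P$. By (2.1) and (2.2), on $\{T<\infty\}$,
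$$
\kappa^{q_0}e^{-C_1K}W(\mathcal P)\le P(F\mid\mathcal F_T)\le e^{C_1K}W(\mathcal P). \tag{3.1}
$$
The lower bound extends to measurable sets of infinite paths contained in $\{R=\infty\}$. To see this, apply it to a cylinder intersected with $\{R>t\}$, let $t\to\infty$, and use the monotone class theorem.

**Lemma 3.4.** *If $\mathcal B$ is invariant and $P(\mathcal B\cap A_u)>0$, then $\mathcal B$ holds almost surely on $\{\sup_tX_t\cdot u=\infty\}$. Consequently:*

*(i) if $P(A_u)>0$, then $P(A_u\cup A_{-u})=1$;*

*(ii) if $P(A_u)=1$, then every invariant event has probability $0$ or $1$.*

*Proof.* By (2.4) and Lemma 3.3, $P(\mathcal B\cap\{R=\infty\})>0$ for some $K$. By (3.1), $P(\mathcal B\mid\mathcal F_{T_n})\ge c$ on $\{T_n<\infty\}$, with $c$ independent of $n$. The first claim follows because $P(\mathcal B\mid\mathcal F_t)\to1_{\mathcal B}$ almost surely. It implies (ii) at once. Taking $\mathcal B=A_u$ and using (2.3) gives (i). ∎

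For integers $b,h\ge0$, define
$$
\mathcal E(b,h)=\{T_{b+h}<\infty,\text{ and }X_t\cdot u<b\text{ for some }t\in[T_{b+h},T_{b+h+1})\}.
$$

**Lemma 3.5.** *If $P(A_u)>0$, then*
$$
\delta(k):=\sup_{b\ge0}\sum_{h\ge k}P(\mathcal E(b,h))\longrightarrow0\qquad(k\to\infty).
$$

*Proof.* Fix $K$ with $P(R=\infty)>0$. An *attempt* starts at a time $T_a$, with $a$ an integer. It fails when the walk deviates from $q_0$ steps $e_u$, or, after these steps, when the translated path reaches its time $R$. Start the first attempt at $T_b$. If an attempt started at $T_a$ fails, its *gain* is the least integer $g$ such that $T_{a+g}$ is not earlier than the failure. The next attempt starts at $T_{a+g}$, if this time is finite.

By (3.1), every attempt has conditional probability at least $c$ of never failing. So the number $F$ of failures satisfies $P(F\ge i)\le(1-c)^i$. An attempt with gain greater than $g\ge q_0$ lasts more than $g$ steps. By the upper bound in (3.1), such a failure has conditional probability at most $CP(g-q_0<R<\infty)$, which tends to $0$ as $g\to\infty$. Thus the total gain $\Gamma$ of all failed attempts is tight, uniformly in $b$.

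On $\mathcal E(b,h)$, some attempt is starting or in progress at time $T_{b+h}$, and it fails in $(T_{b+h},T_{b+h+1})$. Hence $\Gamma>h$, and different values of $h$ correspond to different failures. Therefore
$$
\sum_{h\ge k}1_{\mathcal E(b,h)}\le F\,1_{\{\Gamma>k\}}.
$$
The Cauchy–Schwarz inequality finishes the proof. ∎

## 4. Consequences of coexistence

By Lemma 3.4(i), Theorem 1(a) will follow once we rule out
$$
P(A_\ell)>0\quad\text{and}\quad P(A_{-\ell})>0. \tag{4.1}
$$
**Throughout Sections 4 and 5 we assume (4.1).** We write $T_a=T_a^\ell$. Fix $K$ so that both events $G_\pm=\{R_{\pm\ell,K}=\infty\}$ have positive probability $p_\pm$. By (2.3), almost surely on $G_\pm$ the event $A_{\pm\ell}$ holds.

**Lemma 4.1.** *There are $c_1>0$ and $C_2$ such that for all large $N$,*
$$
P\Big(T_N<\infty,\ \max_{t\le T_N}|X_t|\le C_2N^3\Big)\ge c_1.
$$

*Proof.* Let $\mathcal C_s^\pm=\{x:|x|\le s(1\pm x\cdot\ell)\}$. Let $h_\pm(s)\le\infty$ be the supremum of the integers $h\ge0$ for which
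$$
P\big(G_\pm,\ X[0,T_h^{\pm\ell}]\subset\mathcal C_s^\pm\big)\ge p_\pm/2.
$$
Both functions are nondecreasing and tend to infinity. We claim that for large $s$,
$$
h_+(4s)\ge2h_-(s)\qquad\text{and}\qquad h_-(4s)\ge2h_+(s). \tag{4.2}
$$
This gives $\min(h_+(s),h_-(s))\ge c\sqrt s$ for large $s$, and the lemma follows by taking $s=CN^2$.

By symmetry it suffices to prove the first inequality. If it fails, there is an integer $h$ with $1\le h\le h_-(s)$ and $h_+(4s)<2h$. Consider the paths that stay in $\{x\cdot\ell\ge0\}$ and are stopped on first leaving $\mathcal C_{4s}^+$, at or before $T_{2h}$. This family has weight at least $p_+/2$.

Fix such a path and let $x$ be its endpoint. Then $|x|>4s$ and $x\cdot\ell<2h+1$. Put $a=x/|x|-4s\ell$ and $u=a/|a|$. Every earlier point $y$ of the path satisfies $y\cdot a\le4s<x\cdot a$. So the path ends at a $u$-record.

For large $s$ we have $3s\le|a|\le5s$ and $e_{-\ell}\cdot u\ge1/(2\sqrt d)$. If $y\in\mathcal C_s^-$ has depth $\eta=-y\cdot\ell\ge0$, then $y\cdot a\ge s(3\eta-1)$. Hence $y\cdot u\ge\eta/2-1$, and $y\cdot u\ge0$ if $\eta\ge1$.

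Now append three times the following: $q_0$ steps $e_{-\ell}$, then a translate of a path that is tame for $-\ell$, stays in $\mathcal C_s^-$ and is stopped at $T_h^{-\ell}$. The family of such tame paths has weight at least $p_-/2$. A point at relative depth $\eta$ in one of these three pieces is at distance at least $r+\eta/2$ from the initial path, and at least $r+\eta$ from the earlier appended pieces. So each interaction is at most $C_1K$.

The final height is less than $2h+1-3h\le0$. We conclude that
$$
P(4s<D^\ell<\infty)\ge\frac{p_+}2\Big(\kappa^{q_0}e^{-C_1K}\frac{p_-}2\Big)^3.
$$
The left side tends to $0$ as $s\to\infty$. This proves (4.2). ∎

**Lemma 4.2.** *$\theta(s):=\sup_{|x|\ge s}P(X\text{ visits }x)\to0$ as $s\to\infty$.*

*Proof.* The function $\varphi(x)=P_x^\omega(A_\ell)$ is harmonic for the walk. By ellipticity, $\varphi(0)\in\{0,1\}$ forces $\varphi\equiv0$ or $\varphi\equiv1$. These two events are translation invariant, $\mathbb P$ is ergodic by (M), and $0<\mathbb E\varphi(0)<1$. Hence $0<\varphi(0)<1$ almost surely.

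By Lévy's zero–one law, $\varphi(X_t)\to1_{A_\ell}$ almost surely. By stationarity, for $\eta>0$,
$$
P(X\text{ visits }x)\le\mathbb P\big(\varphi(0)\notin[\eta,1-\eta]\big)+P\big(\varphi(X_t)\in[\eta,1-\eta]\text{ for some }t\ge|x|\big).
$$
Let $|x|\to\infty$ and then $\eta\to0$. ∎

**Lemma 4.3.** *Every unit vector $u$ is soft.*

*Proof.* It suffices to show that one of $\pm u$ is soft. Indeed, if exactly one were soft, Lemmas 3.3(i) and 3.4(ii) would give $P(A_\ell)\in\{0,1\}$, contrary to (4.1).

Choose a unit lattice vector $e$ with $e\cdot\ell\ge0$ and $e\cdot u\ne0$. By ellipticity, almost surely on $G_+$, for every $m$ some time $T_n$ is followed by $m$ steps $e$. Such a run begins and ends at $\ell$-records. Thus $|X_t\cdot u|$ is unbounded along $\ell$-records. After replacing $u$ by $-u$ if necessary, there is an event of probability $2p>0$ on which $G_+$ holds and $X_t\cdot u$ is unbounded above along $\ell$-records.

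Given $L$, consider the paths that are tame for $\ell$ and are stopped at the first $\ell$-record with $X_t\cdot u\ge L+q_0$. For some $t_L$, those of length at most $t_L$ have weight at least $p$. Concatenate $n$ of them, each preceded by $q_0$ steps $e_\ell$. By (3.1), the resulting family has weight at least $c^n$, where $c$ does not depend on $L$.

Its members gain at least $nL$ in direction $u$, and stay in $\{x\cdot u\ge-t_L-q_0\}$. Prepending a fixed number of steps $e_u$ therefore gives $s_u(nL)\ge c_Lc^n$ for all $n$. Since $L$ is arbitrary, $u$ is soft. ∎

**Lemma 4.4 (steering).** *For every $\varepsilon>0$ there are a convex polytope $\mathcal K$ containing the closed unit ball and a constant $C_3$ with the following property. Let $\rho\ge1$, and let $U,V\subset\mathbb Z^d$ be finite. Suppose that $y\in V$, that $x$ is a site of $y-\rho\mathcal K$, and that $U\cap(y-\rho\mathcal K)=\emptyset$. Then for every bounded function $f\ge0$ of $\omega|_{U\cup V}$,*
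$$
\mathbb E\big[f\,P_x^\omega(X\text{ visits }V\text{ within }C_3\rho\text{ steps})\big]\ge C_3^{-1}e^{-2\varepsilon\rho}\,\mathbb Ef.
$$

*Proof.* Consider the vectors $\xi=\varepsilon v/\alpha$, where $(v,\alpha)$ ranges over all tubes. By Lemmas 3.1 and 4.3, their projections on every unit vector are unbounded above. So their convex hull is $\mathbb R^d$. Choose finitely many of them whose convex hull $\mathcal K$ contains the closed unit ball. The constants below depend on this choice. By ellipticity we may assume that $\rho$ is large.

Applying Carathéodory's theorem in a facet of $\mathcal K$, write
$$
y-x=\sum_{i=1}^m\lambda_i\xi_i,\qquad\lambda_i\ge0,\qquad\sum_i\lambda_i\le\rho,
$$
where the $\xi_i=\varepsilon v_i/\alpha_i$ are linearly independent vertices of $\mathcal K$. For each $i$ with $\lambda_i>\sqrt\rho$, define the segment
$$
\Gamma_i=\Big\{x+\sum_{j<i}\lambda_j\xi_j+s\xi_i:\ \sqrt\rho\le s\le\lambda_i\Big\}.
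$$
It lies in $y-(\rho-\sqrt\rho)\mathcal K$, so its distance from $U$ is at least $\sqrt\rho$. If $i<j$, a point of $\Gamma_j$ minus a point of $\Gamma_i$ has $\xi_j$-coefficient at least $\sqrt\rho$. By linear independence, $\operatorname{dist}(\Gamma_i,\Gamma_j)\ge c\sqrt\rho$.

From a lattice point nearest to the start of $\Gamma_i$, use the tube $(v_i,\alpha_i)$ with $\lfloor\varepsilon(\lambda_i-\sqrt\rho)/\alpha_i\rfloor$ periods. This is a family of weight at least $e^{-\varepsilon\lambda_i}$. Its members have length at most $C\rho$, stay within distance $C$ of $\Gamma_i$, and end within distance $C$ of the end of $\Gamma_i$. Connectors of length at most $C\sqrt\rho$ join $x$, these families in order, and $y$.

Modify this itinerary as follows. As soon as a tube path comes within distance $\sqrt\rho$ of $V$, cut it there and finish with a connector of length at most $C\sqrt\rho$ to $V$. For each tube, the distinct paths obtained after cutting form a family of no smaller weight.

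For each of these paths $\pi$, the set $\pi^\circ$ has at most $C\rho$ sites. It is at distance at least $c\sqrt\rho$ from $U$, from $V$ and from the other tubes. By (2.1), its interaction with the union of these sets is at most $1$.

Apply (2.2) successively. Stage $i$ multiplies the $f$-weighted mass of the unfinished itineraries by at least $e^{-1}\kappa^{C\sqrt\rho}e^{-\varepsilon\lambda_i}$. This factor is at most $1$, so the same lower bound applies to itineraries that have already finished. The total mass is therefore at least $e^{-d}\kappa^{C'\sqrt\rho}e^{-\varepsilon\rho}\,\mathbb Ef$. Every itinerary visits $V$ within $C'\rho$ steps. ∎

## 5. Coexistence is impossible

We need a truncated, second-moment version of the estimate on posterior maxima in [O1, Lemma 6.1].

**Lemma 5.1.** *Let $(w_t(z))_{t\ge0}$, $z\in\Lambda$, be finitely many nonnegative martingales with $\sum_zw_t(z)\le1$. Let $\tau$ be a stopping time and $B\ge1$. On $\{\tau<\infty\}$ put*
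$$
\Phi=\sum_z\min\Big(\sup_{t\ge\tau}w_t(z),\ e^Bw_\tau(z)\Big),
$$
*and put $\Phi=0$ otherwise. Then $E\Phi^2\le8B^2$.*

*Proof.* For $t\ge\tau$, define $\Phi_t$ in the same way with the supremum restricted to $[\tau,t]$, and put $\Phi_{\tau-1}=0$. The increments of this process lie in $[0,1]$. By the maximal inequality,
$$
E[\Phi-\Phi_t\mid\mathcal F_t]\le\sum_{z:\,w_\tau(z)>0}\int_{w_\tau(z)}^{e^Bw_\tau(z)}\frac{w_t(z)}{\lambda}\,d\lambda\le B\qquad\text{on }\{\tau\le t\}.
$$
In particular $E\Phi\le B+1$. Since $\Phi^2\le2\sum_{t\ge\tau}(\Phi_t-\Phi_{t-1})(\Phi-\Phi_{t-1})$, we obtain $E\Phi^2\le2(B+1)E\Phi\le8B^2$. ∎

We now derive a contradiction from (4.1). We run the walk up to height $n$ and start an independent descending path at its endpoint. The two paths touch, so there is a first time at which they interact appreciably. We show that this time can be neither early nor late.

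Fix $\mathcal K$ and $C_3$ from Lemma 4.4 with $\varepsilon=\gamma/8$. Let $\delta$ be the function of Lemma 3.5 for the direction $\ell$. Fix an integer $k\ge1$. Take a large integer $J_0$ with $2^{J_0-1}\ge k$, and put $N=2^{2J_0}$. For integers
$$
N\le n<2N,\qquad J_0<J\le2J_0,
$$
put $b=n-2^J\ge0$. We write $\langle\cdot\rangle$ for the uniform average over these pairs $(n,J)$. Constants $c,C$ do not depend on $k,J_0,n,J$, or on the indices $j,\rho$ below.

### Step 1. Information about the endpoint

On $\{T_n<\infty\}$ let $Z=X_{T_n}$. Events involving $Z$ are understood to include $T_n<\infty$. Put
$$
\Lambda=\{z\in\mathbb Z^d:\ n\le z\cdot\ell<n+1,\ |z|\le C_2(2N)^3\}.
$$
Then $P(Z\in\Lambda)\ge c_1$ by Lemma 4.1, and $\log(|\Lambda|+1)\le CJ_0$.

For $z\in\Lambda$, let $w_t(z)=P(Z=z\mid\mathcal F_t)$, with $w_\infty(z)$ its limit. Put $\tau_j=T_{n-2^j}$ for $0\le j\le2J_0$, and $\tau_{-1}=T_n$. On $\{Z\in\Lambda\}$ define
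$$
L_j=\log\frac{\max_{\tau_j\le t\le\tau_{j-1}}w_t(Z)}{w_{\tau_j}(Z)}\ge0,
$$
and put $L_j=0$ otherwise. We claim that
$$
\sum_{j=0}^{2J_0}EL_j\le CJ_0. \tag{5.1}
$$

Fix $z$ and $j$. Write $a=w_{\tau_j}(z)$ and $a'=w_{\tau_{j-1}}(z)$, and let $a^*$ be the supremum of $w_t(z)$ between these times. Where $a=0$ all three vanish, and the expressions below are read as $0$. Put
$$
m:=E[L_j;\,Z=z]=E[a'\log(a^*/a)]\le E[a\log(1/a)]<\infty.
$$
Doob's inequality gives $\lambda P(a^*>\lambda\mid\mathcal F_{\tau_j})\le E[a'1_{\{a^*>\lambda\}}\mid\mathcal F_{\tau_j}]$. Integrating against $d\lambda/\lambda$ over $\lambda>a$ yields $Ea^*\le w_0(z)+m$. Since $a'\log(a^*/a')\le a^*/2$, we get $m\le E[a'\log(a'/a)]+(w_0(z)+m)/2$. That is,
$$
m\le2E[a'\log a'-a\log a]+w_0(z).
$$
The first term telescopes in $j$, and $w_{\tau_{-1}}(z)\in\{0,1\}$. By Jensen's inequality, the sum over $j$ is at most $2w_0(z)\log(1/w_0(z))+(2J_0+1)w_0(z)$. Summing over $z$ proves (5.1).

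Put $B_j=B(1+J-j)^2$ and
$$
G=\{Z\in\Lambda,\ L_j\le B_j\text{ for all }0\le j\le J\}.
$$
For each $n$, (5.1) gives
$$
\frac1{J_0}\sum_{J}\sum_{j\le J}\frac{EL_j}{B(1+J-j)^2}\le\frac CB.
$$
By Markov's inequality, we can fix $B\ge1$, independent of $k$ and $J_0$, so that
$$
\langle P(G)\rangle\ge c_1/2. \tag{5.2}
$$

### Step 2. An independent descending path

For $z\in\Lambda$, let $\mathcal Y_z$ be the family of paths from $z$ that stay in $\{x\cdot\ell\le z\cdot\ell\}$ and are stopped on first entering $\{x\cdot\ell<b\}$. Its weight is at least $p_-$. Define a measure $Q$ on pairs $(X,Y)$ by
$$
Q[F]=\sum_{z\in\Lambda}\sum_{Y\in\mathcal Y_z}W(Y)\,E[F(X,Y);\,Z=z].
$$
By (5.2), $\langle Q(G)\rangle\ge c$. We also write $Y$ for the set of sites of the path $Y$.

Let $\sigma$ be the first time $t$ at which
$$
\sum_{x\in X[0,t]}e^{-\gamma\operatorname{dist}(x,Y)}\ge e^{-\gamma r}.
$$
Since $Z\in Y$, we have $\sigma\le T_n$ under $Q$. If $\pi=(X_0,\dots,X_t)$ with $t\le\sigma$, then $\operatorname{dist}(\pi^\circ,Y)>r$ and $I(\pi^\circ,Y)\le C_1$. Hence
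$$
W(\pi)W(Y)\le e^{C_1}\,\mathbb E[p_\omega(\pi)p_\omega(Y)]. \tag{5.3}
$$

For integers $\rho\ge1$, let $S(y,\rho)$ be the first time $X$ is in $y-\rho\mathcal K$, and put
$$
\nu_\rho=\#\{y\in Y:S(y,\rho)\le\sigma\}.
$$
If $x\in X[0,\sigma]$ and $\rho-1\le\operatorname{dist}(x,Y)<\rho$, then a point of $Y$ nearest to $x$ is counted in $\nu_\rho$. So there are at most $C\rho^d\nu_\rho$ such sites $x$. The definition of $\sigma$ now gives
$$
c\le\sum_{\rho\ge1}\rho^de^{-\gamma\rho}\,\big\langle Q[\nu_\rho1_G]\big\rangle. \tag{5.4}
$$
Write $\nu_\rho=\nu_\rho^{\rm early}+\nu_\rho^{\rm late}$, according to whether $S(y,\rho)<T_{b+k}$ or not.

### Step 3. Early approaches

Call a site $y$ a *candidate* if $y\cdot\ell\ge b-1$ and $S(y,\rho)<T_{b+k}$. This depends only on $X$, and every point counted in $\nu_\rho^{\rm early}$ is a candidate.

Each candidate lies within $C\rho$ of a site of $X[0,T_{b+k})$ with height at least $b-1-C\rho$. By Lemma 3.2, the expected number of candidates is at most $C(k)\rho^de^{\gamma\rho/4}$. A candidate $y$ also satisfies $|Z-y|\ge2^{J_0}-k-C\rho$. By stationarity, the members of $\mathcal Y_Z$ containing it have weight at most $\theta(2^{J_0}-k-C\rho)\le1$. Thus
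$$
Q[\nu_\rho^{\rm early}]\le C(k)\,\rho^de^{\gamma\rho/4}\,\theta(2^{J_0}-k-C\rho).
$$
By Lemma 4.2 and dominated convergence, for fixed $k$,
$$
\lim_{J_0\to\infty}\sum_{\rho\ge1}\rho^de^{-\gamma\rho}\big\langle Q[\nu_\rho^{\rm early}]\big\rangle=0. \tag{5.5}
$$

### Step 4. Late approaches

Fix $\rho$. Put $\tilde\tau_j=\tau_j$ for $0\le j<J$, and $\tilde\tau_J=T_{b+k}$. Then $\tau_j\le\tilde\tau_j\le\tau_{j-1}$, and the intervals $[\tilde\tau_j,\tau_{j-1}]$, $0\le j\le J$, cover $[T_{b+k},T_n]$.

For $z\in\Lambda$, $Y\in\mathcal Y_z$ and $y\in Y$, let $\Pi_j(z,Y,y)$ be the set of paths $\pi=(x_0,\dots,x_t)$ from $0$ along which
$$
t=S(y,\rho)\le\sigma,\qquad\tilde\tau_j\le t\le\tau_{j-1},\qquad w_t(z)\le e^{B_j}w_{\tau_j}(z).
$$
Given $z,Y,y$, these conditions are determined by $\pi$. Write $w_\pi(z)$ for the value of $w_t(z)$ on $\pi$. The probability that $X$ begins with $\pi$ and $Z=z$ is $W(\pi)w_\pi(z)$. By the definition of $G$,
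$$
Q[\nu_\rho^{\rm late}1_G]\le\sum_{j=0}^Jm_j,\qquad
m_j:=\sum_{z\in\Lambda}\sum_{Y\in\mathcal Y_z}\sum_{y\in Y}\sum_{\pi\in\Pi_j(z,Y,y)}W(\pi)W(Y)w_\pi(z). \tag{5.6}
$$

We now place the two paths in a common environment and make them meet. Let $H(\pi,Y)$ be the event that $X$ begins with $\pi$ and visits $Y$ during $[t,t+C_3\rho]$. Apply (5.3), and then Lemma 4.4 with $U=\pi^\circ$, $V=Y$, $x=x_t$ and $f=p_\omega(\pi)p_\omega(Y)$. The hypotheses of that lemma hold because $t=S(y,\rho)$. We obtain
$$
W(\pi)W(Y)\le Ce^{\gamma\rho/4}\,\mathbb E\big[p_\omega(Y)\,P_0^\omega(H(\pi,Y))\big]. \tag{5.7}
$$

Put $n'=n+\lceil C_3\rho\rceil+1$ and
$$
\Phi_j(z)=1_{\{\tau_j<\infty\}}\min\Big(\sup_{s\ge\tau_j}w_s(z),\ e^{B_j}w_{\tau_j}(z)\Big),\qquad\Phi_j=\sum_z\Phi_j(z).
$$
These are functions of $X$ alone. For $\pi\in\Pi_j(z,Y,y)$, three facts hold on $H(\pi,Y)$.

1. We have $w_\pi(z)\le\Phi_j(z)$.
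2. The path $Y$ meets $X[\tilde\tau_j,T_{n'})$, because $t+C_3\rho\le T_n+C_3\rho<T_{n'}$.
3. The first visit of $X$ to $Y$ occurs during $[t,t+C_3\rho]$, because $\pi^\circ$ misses $Y$. Its location is therefore within $C\rho$ of $y$.

Given $X$, the point $y$ determines $\pi$. By the third fact, for given $X$ and $Y$ the event $H(\pi,Y)$ occurs for at most $C\rho^d$ pairs $(y,\pi)$. Inserting (5.7) in (5.6) gives
$$
m_j\le C\rho^de^{\gamma\rho/4}\,E\Big[\sum_z\Phi_j(z)\sum_{Y\in\mathcal Y_z}p_\omega(Y)\,1\{Y\text{ meets }X[\tilde\tau_j,T_{n'})\}\Big]. \tag{5.8}
$$

Let $g(x)$ be the $P_x^\omega$-probability of reaching a height less than $b$ before reaching a height at least $n'$. Put
$$
g_j^*=\sup\{g(X_t):\tilde\tau_j\le t<T_{n'}\},
$$
with $\sup\emptyset=0$. Fix $\omega$ and $X$, and consider a second walk started from $z$ in the same environment. The members of $\mathcal Y_z$ go below $b$ before reaching $n'$. So the strong Markov property, at the second walk's first visit to the fixed set $X[\tilde\tau_j,T_{n'})$, bounds the inner sum in (5.8) by $g_j^*$. This bound does not depend on $z$.

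Under $P_0^\omega$, consider $g(X_t)$ from time $\tilde\tau_j$ until the next exit from $\{b\le x\cdot\ell<n'\}$. This is a martingale. Its supremum is $g_j^*$, and its terminal value is the indicator of exit through the bottom. Doob's $L^2$ inequality gives $E(g_j^*)^2\le4\psi_j$, where
$$
\psi_j=P\big(X_t\cdot\ell<b\text{ for some }t\in[\tilde\tau_j,T_{n'})\big).
$$
Lemma 5.1, applied in the annealed filtration $(\mathcal F_t)$, gives $E\Phi_j^2\le8B_j^2$. By Cauchy–Schwarz,
$$
m_j\le C\rho^de^{\gamma\rho/4}E[\Phi_jg_j^*]\le C\rho^de^{\gamma\rho/4}B_j\sqrt{\psi_j}. \tag{5.9}
$$

### Step 5. Summing the scales

By Lemma 3.5, $\psi_J\le\delta(k)$. For $j<J$, put $M=2^J$. Then
$$
\psi_j\le\sum_{h=M-2^j}^{M+\lceil C_3\rho\rceil}P(\mathcal E(b,h)),
$$
and every $h$ in this sum is at least $M/2$.

Fix such an $h$, and let $b$ run through a block of $M/4$ consecutive nonnegative integers with largest element $b'$. We have $\mathcal E(b,h)\subset\mathcal E(b',b+h-b')$. The numbers $b+h-b'$ are distinct and at least $M/4\ge k$. So the sum of $P(\mathcal E(b,h))$ over the block is at most $\delta(k)$.

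As $n$ runs through $[N,2N)$, the values $b=n-M$ split into $4N/M$ such blocks. Hence, for every $J$ and all $0\le j\le J$,
$$
\frac1N\sum_{n=N}^{2N-1}\psi_j\le C\rho\,2^{j-J}\delta(k).
$$
Combining this with (5.6), (5.9) and Jensen's inequality,
$$
\big\langle Q[\nu_\rho^{\rm late}1_G]\big\rangle\le C\rho^{d+1}e^{\gamma\rho/4}\sqrt{\delta(k)}\,\sum_{i\ge0}B(1+i)^22^{-i/2}\le C\rho^{d+1}e^{\gamma\rho/4}\sqrt{\delta(k)}.
$$
Insert this bound and (5.5) into (5.4), and let $J_0\to\infty$. We get
$$
c\le C\sqrt{\delta(k)}\qquad\text{for every }k,
$$
with $c,C$ independent of $k$. This contradicts Lemma 3.5.

Thus (4.1) is impossible. By Lemma 3.4(i), this proves Theorem 1(a). Part (c) then follows from Lemma 3.4(ii). ∎

## 6. The law of large numbers

In this section $u$ is a unit lattice vector, so $e_u=u$. We write $T_n=T_n^u$ and $D=D^u$.

**Lemma 6.1.** *If $P(A_u)=1$, then $X_t\cdot u/t$ converges almost surely to a constant.*

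*Proof.* Fix $K$ with $P(R=\infty)>0$, and let $\Delta_j=T_{j+1}-T_j$. On the compact space of sequences with values in $\mathbb N\cup\{\infty\}$, let $\mu$ be a subsequential weak limit of
$$
\frac1m\sum_{n<m}\operatorname{Law}\big((\Delta_{n+q_0+j})_{j\ge0}\big).
$$
The measure $\mu$ is shift invariant. By (3.1) at time $T_n$, each law in this average dominates $c\,P((\Delta_j)_{j\ge0}\in\cdot\,,\ R=\infty)$. Testing against nonnegative continuous functions shows that $\mu$ dominates it too.

By the ergodic theorem for nonnegative functions, the averages of the coordinates converge in $[1,\infty]$, $\mu$-almost surely. Hence $T_n/n$ converges in $[1,\infty]$ almost surely on $\{R=\infty\}$.

On this event $X_t\cdot u\ge0$, so an infinite limit gives $X_t\cdot u/t\to0$. If the limit $a$ is finite, then $\Delta_n=o(n)$. Since $n-\Delta_n\le X_t\cdot u\le n$ for $T_n\le t<T_{n+1}$, we get $X_t\cdot u/t\to1/a$.

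So $X_t\cdot u/t$ converges with positive probability. The event of convergence is invariant, and so is the event of convergence to a limit below any given number. Lemma 3.4(ii) finishes the proof. ∎

**Lemma 6.2.** *If $P(A_u)=0$, then $\limsup_tX_t\cdot u/t\le0$ almost surely.*

*Proof.* It suffices to show that $P(\liminf_mT_m/m<a)=0$ for each integer $a\ge1$. Put $K=4a/(1-e^{-\gamma})$. For an integer $h$ to be chosen, call the level $n$ *light* if $T_{n+h}<\infty$ and
$$
\Sigma_n:=\sum_{t<T_{n+h}}1_{\{X_t\cdot u\ge n\}}\,e^{-\gamma(X_t\cdot u-n)}\le K.
$$
We have $\sum_{n<m}\Sigma_n\le T_{m+h}/(1-e^{-\gamma})$. On $\{\liminf T_m/m<a\}$, this is at most $Km/2$ for infinitely many $m$. On that event the light levels therefore have upper density at least $1/2$, whatever $h$ is.

We will choose $h$ so that, for all $n$,
$$
P(n\text{ is light}\mid\mathcal F_{T_n})\le1/4. \tag{6.1}
$$
Lightness of $n$ is $\mathcal F_{T_{n+h}}$-measurable. So (6.1) and the strong law for bounded martingale differences, applied along each residue class modulo $h$, show that the upper density is almost surely at most $1/4$. This proves the lemma.

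By (2.3), $P(D=\infty)=0$. Choose positive integers $f(m)$ with
$$
\sum_{m\ge1}(2d)^me^{C_1K}P(D>f(m))\le1/4.
$$
Fix $n$, and let $T_n=\zeta_1<\zeta_2<\cdots$ be the times spent in $H=\{x\cdot u\ge n\}$. Let $F_m$ be the event that

- $\zeta_m<\infty$ and $X_{\zeta_m}\cdot u=n+r$;
- the set $X[\zeta_m,\zeta_m+f(m)]$ lies in $\{x\cdot u\ge n+r\}$;
- the sum of $e^{-\gamma(x\cdot u-n)}$ over this set is at most $K$.

Let $\omega'$ be $\omega$ with all transition vectors in $H$ replaced by the uniform one. Split a path realizing $F_m$ at the times $T_n$ and $\zeta_m$ into pieces $\pi_0,\pi_1,\pi_2$. The middle piece takes fewer than $m$ steps from sites of $H$, so $p_\omega(\pi_1)\le(2d)^mp_{\omega'}(\pi_1)$. The product $p_\omega(\pi_0)p_{\omega'}(\pi_1)$ depends only on sites outside $H$. By (2.1) and (2.2), we may factor out $W(\pi_2)$ at the cost of a factor $e^{C_1K}$.

The sum of $W(\pi_2)$ is at most $P(D>f(m))$, and the sum of $p_{\omega'}(\pi_1)$ is at most $1$. Therefore
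$$
P(F_m\mid\mathcal F_{T_n})\le(2d)^me^{C_1K}P(D>f(m)).
$$

Suppose that $n$ is light and no $F_m$ occurs. Before $T_{n+h}$, the walk spends at most $Ke^{\gamma r}$ time units in $\{n\le x\cdot u<n+r\}$. It thus makes at most that many excursions into $\{x\cdot u\ge n+r\}$. An excursion beginning at $\zeta_m$ occupies at most $f(m)$ of the times before $T_{n+h}$, since otherwise $F_m$ would occur.

By induction over these excursions, the total time spent in $H$ before $T_{n+h}$ is bounded by a number $h_0$ depending only on $K,f,r,\gamma$. But this time is at least $h$. Choosing $h>h_0$, we conclude that lightness implies $\bigcup_mF_m$, which gives (6.1). ∎

*Proof of Theorem 1(b).* Fix a coordinate vector $e_i$. By part (a), either one of $P(A_{e_i})$ and $P(A_{-e_i})$ equals $1$, or both vanish. In the first case, $X_t\cdot e_i/t$ converges almost surely to a constant by Lemma 6.1. In the second, it converges to $0$ by Lemma 6.2 applied to $\pm e_i$. ∎
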